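\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,cite,hyperref}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\bR}{\mathbb R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\tT}{\mathsf T}
\newcommand{\p}{\partial}
\newcommand{\g}{\gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

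\title[ ]{Geometric boundary data in General Relativity for all time:\\ Nonlinear stability of a black hole in a cavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Schwarzschild black hole of mass $m$, enclosed by a static round wall of radius $2m<R<3m$, is nonlinearly asymptotically stable for the vacuum Einstein equations with Dirichlet boundary data. No symmetry is assumed. Every small perturbation has a solution for all future time, which stays close to the Schwarzschild metric and converges to a stationary black hole determined by its Brown--York energy and angular momentum. The range of radii is exactly the one in which York found the black hole to be thermodynamically stable.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=I\times S$ be a $4$-manifold with a timelike boundary $\cC=I\times\Si$. The initial boundary value problem (IBVP) asks to determine a solution of
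\be\label{Ein}
\Ric_g=0
\ee
from initial data $(g_S,K)$ on $S$ and boundary data on $\cC$. One wants the boundary data to be geometric, that is, built from the induced metric $g_\cC$ and the second fundamental form $A$ of $\cC$.

The first well-posed formulations \cite{FN}, \cite{KRSW} use data which depend on the gauge, cf.~\cite{F}. Totally geodesic boundaries were treated in \cite{FS}. An and Anderson have studied geometric data systematically. For the conformal class of $g_\cC$ together with the mean curvature $H$, they obtain in \cite{III} uniqueness and dense range for the linearized problem at a class of backgrounds; continuous dependence fails for these data \cite{LRSW}. A twisted form of Dirichlet data is well-posed, but is not fully geometric \cite{II}. For Dirichlet data $g_\cC$, they obtain well-posedness in \cite{I} when the Brown--York tensor $\Pi=Hg_\cC-A$ is a suitable Lorentz metric.

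These results are local in time, and the long-time problem is set aside in \cite{III}. It is the long-time problem, however, which underlies the oldest use of a finite boundary. York \cite{Y} defined the canonical ensemble by placing a black hole of mass $m$ inside a static round wall of radius $R$ with fixed induced metric. He found that the heat capacity is positive exactly when $2m<R<3m$. We prove that in this whole range the black hole is also a stable equilibrium of \eqref{Ein}.

\medskip

Scale so that $R=1$, and fix $m\in(\frac13,\frac12)$. In Painlev\'e--Gullstrand coordinates the Schwarzschild metric is
\be\label{gm}
g_m=-dt^2+(dr+b\,dt)^2+r^2g_{S^2},\qquad b=\sqrt{2m/r}.
\ee
Let $S=[\frac12,1]\times S^2$, $\hat S=[\frac14,1]\times S^2$ and $S_t=\{t\}\times S$. The inner boundary lies inside the black hole. It is spacelike and carries no boundary condition. The wall is $\cC=\{r=1\}$, with cross-sections $\Si_t$, and the boundary condition is
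\be\label{Dir}
g_\cC=\g:=-N^2dt^2+g_{S^2},\qquad N=\sqrt{1-2m}.
\ee
Up to isometry, $\g$ is the unit cylinder, whatever the value of $m$.

Initial data $(g_S,K)$ on $\hat S$ are called \emph{compatible} if they are induced by a smooth Lorentz metric which satisfies \eqref{Dir} and whose Ricci curvature vanishes to infinite order at $t=0$. This expresses the constraint equations and the corner conditions, and is necessary for a smooth solution to exist.

\begin{theorem}\label{ThmI}
Let $n\ge2$ and $\delta>0$. For all compatible initial data sufficiently close in $C^\infty$ to those of $g_m$, there is a smooth vacuum metric $g$ on $[0,\infty)\times S$ which induces the given data on $S_0$, satisfies \eqref{Dir}, and obeys
$$\|g-g_m\|_{C^n([0,\infty)\times S)}\le\delta.$$
The solution is geometrically unique: another smooth solution of \eqref{Ein}, \eqref{Dir} with the same Cauchy data on a slice $S_t$ is isometric to $g$ in a future neighborhood of $S_t\cap\{r>\frac12\}$, by a map fixing the slice and the wall.
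\end{theorem}

In particular the wall is future complete, and no singularity is visible from it. Let $T=N^{-1}\p_t$ on $\cC$ and let $\Omega_i$ be the rotation fields of $S^2$. The Brown--York charges \cite{BY}
\be\label{charges}
E=1-\frac1{8\pi}\int_{\Si_t}\tr_{S^2}A,\qquad J_i=\frac1{8\pi}\int_{\Si_t}A(T,\Omega_i)
\ee
are independent of $t$. They determine the final state.

\begin{theorem}\label{ThmII}
For data sufficiently close to those of $g_m$, the metric of Theorem \ref{ThmI} satisfies
$$\|g-g_{E,J}\|_{C^n([t,t+1]\times S)}\to0\quad\text{as }t\to\infty.$$
Here $g_{E,J}$ is a stationary axisymmetric $C^n$ solution of \eqref{Ein}, \eqref{Dir}, which depends on the data only through $(E,J)$. If $J=0$, it is isometric to a region of the Schwarzschild metric of mass $E-E^2/2$. If the data are invariant under the antipodal map of $S^2$, the convergence is exponential.
\end{theorem}

Nonlinear stability of black holes is known in settings where radiation escapes, to infinity or through a cosmological horizon, cf.~\cite{HV}, \cite{DHRT}, \cite{KS}. With reflecting conditions at an anti-de Sitter boundary, linear perturbations of a black hole decay only logarithmically \cite{HS}, \cite{GH}, and nonlinear waves can be weakly turbulent \cite{KM}. Linear modes in the presence of Dirichlet walls were studied in \cite{AKMS}. To our knowledge, the theorems above are the first nonlinear stability results without symmetry for a black hole with a reflecting boundary.

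\medskip

The proof has three parts. First, Dirichlet data lose derivatives at the level of the metric \cite{I}. We show that there is no loss for the pair formed by the Weyl tensor and $A$, so that local estimates can be iterated.

Second, high frequencies decay, and here $R<3m$ enters twice. The wall lies inside the photon sphere, so every reflected light ray falls into the black hole. The wall also carries bending waves, with squared speed $(1-m)/(2-4m)$. This exceeds $1$ exactly when $R<3m$, and so the bending waves radiate into the cavity and are damped.

Third, the linearized problem has undamped modes, in which the black hole oscillates about the center of the cavity at the Kepler frequency $\sqrt m$. We bound their amplitude by means of the area theorem, and show that they lose energy at second order. Because of these modes we obtain no rate of convergence for general data. We make no claim for $R\ge3m$, where rays are trapped.

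Several ideas come from earlier work. The displacement of the wall, the wave equation for it given by the Hamiltonian constraint, and the use of the Nash--Moser theorem are due to An and Anderson \cite{I}. Apart from the inner boundary, our local existence theorem is a special case of theirs; we give a proof because the estimate behind it is needed later. The high frequency argument follows the compactness method of control theory \cite{BLR}, \cite{Ge}, together with the red-shift \cite{DR}, \cite{Va}. The use of the second variation of the area is in the spirit of \cite{HW}, and the second order damping is an instance of the mechanism in \cite{SW}.

Background material is collected in \S2 and the local theory is given in \S3. The equations for the curvature are derived in \S4 and analysed at high frequency in \S5. The linearized equations are studied in \S6 and the horizon in \S7. The proofs are completed in \S8.

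\section{Background Material}

\subsection{The cavity.}
Put $F=1-2m/r$, and let $\Delta$ be the Laplacian of $S^2$. The field $U=\p_t-b\,\p_r$ is the unit normal to the slices of $g_m$, and it is geodesic. We write $\dot v=\p_tv$ and $v'=(b\,\p_t+F\p_r)v$. Off the horizon $\{r=2m\}$, these are the derivatives in Schwarzschild time and in the tortoise coordinate $x$, where $dx=dr/F$ and $x=0$ on $\cC$.

Let $\nu$ be the outward unit normal to $\cC$. For any metric set $P=\Pi^{ab}\nabla_a\nabla_b$, where $\nabla$ is the connection of $g_\cC$. For $g_m$,
\be\label{Am}
A_m=Ng_{S^2}-\tfrac mN\,T^\flat\otimes T^\flat,\qquad P_m=-2N\,T^2+\big(N+\tfrac mN\big)\Delta .
\ee
The hypothesis $3m>1$ gives
\be\label{key}
\p_r(F/r^2)=2(3m-r)/r^4>0\ \text{ on }S,\qquad N+\tfrac mN>2N.
\ee
By the second inequality, the characteristic covectors of $P_m$ are timelike for $\g$, and $P_m-c_*\Box_\g$ is elliptic for any constant $c_*\in(2N,N+m/N)$.

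If $g$ solves \eqref{Ein}, \eqref{Dir} and has Weyl tensor $W$, the Gauss and Codazzi equations on $\cC$ are
\be\label{GC}
W(\nu,\cdot,\nu,\cdot)=HA-A^2-\Ric_\g,\qquad W_{abc\nu}=\nabla_aA_{bc}-\nabla_bA_{ac}.
\ee
Their traces are the constraints
\be\label{constr}
H^2-|A|^2=2,\qquad \mathrm{div}_\g\Pi=0.
\ee
The second constraint shows that the charges \eqref{charges} are conserved. Note that they are affine functions of $A$.

\subsection{Geometry at the corner.}
Call a tensor \emph{flat} if it vanishes to infinite order at $t=0$.

\begin{lemma}\label{corner}
Consider compatible data near those of $g_m$. After a diffeomorphism fixing the initial slice and the wall, the metric in the definition of compatibility has a Taylor series at $t=0$ which is determined by the data. For any $t_1$, it may be replaced by a metric $\hat g$ on $[0,t_1]\times\hat S$ with this Taylor series and satisfying \eqref{Dir}, such that $\hat g\to g_m$ in $C^\infty$ as the data tend to those of $g_m$.
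\end{lemma}

\begin{proof}
Extend the metric smoothly across the boundary, and pull it back by the map which matches its Gaussian coordinates off the slice with those of $g_m$. By the Einstein equations, the Taylor series of the resulting metric $g'$ is a continuous function of the data. The wall is now given by an embedding $\iota$ with $\iota^*g'=\g$.

Since $\Si_0$ is totally geodesic for $\g$, the vector $\iota_*T$ is the future unit normal to $\Si_0$ which is orthogonal to its spacelike mean curvature vector. This determines the corner angle. The curves tangent to $T$ are geodesics of $\g$, so their acceleration is $-A(T,T)\nu$. The first equation in \eqref{constr}, which holds to infinite order, is linear in $A(T,T)$ with coefficient $-2\tr_{S^2}A\ne0$. Hence $T^2\iota$ is a smooth function of derivatives of $\iota$ containing at most one $T$. So the Taylor series of $\iota$ is a continuous function of the data.

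In Cartesian coordinates, pull $g'$ back by $(t,r\omega)\mapsto(t,r\omega)+\iota(t,\omega)-(t,\omega)$, $\omega\in S^2$. This gives the first statement. Borel's construction, applied to the difference of the Taylor series from that of $g_m$, gives the second.
\end{proof}

\subsection{The free-fall gauge.}
A \emph{cavity solution} is a solution of \eqref{Ein}, \eqref{Dir} on $I\times S$ with
\be\label{gauge}
g(U,\cdot)=g_m(U,\cdot).
\ee
Then $U$ is a unit geodesic field for $g$. Since $U$ is transverse to $\cC$, we have $g=g_m$ at all points of $\cC$.

A solution near $g_m$ is brought to this gauge as follows. From each point of $\cC$, shoot the $g$-geodesic whose velocity has the same tangential and normal components as $U$ has for $g_m$. Map the integral curve of $U$ to this geodesic by proper time. The pulled back metric satisfies \eqref{gauge} on $\cC$, and hence everywhere, because $\cL_U(U^\flat)=0$ for a unit geodesic field. The fall across $S$ takes time less than $1$, so the construction at time $t$ involves only times near $[t-1,t]$.

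\subsection{Function spaces.}
By embedding vector bundles in trivial ones, we treat tensors as vector valued functions. For $\mu\ge1$ put
$$\|v\|_s=\sum_{|\beta|\le s}\mu^{s-|\beta|}\|e^{-\mu t}\p^\beta v\|_{L^2(\bR\times S)},\qquad |f|_s=\|(\mu^2-\p_t^2-\Delta)^{s/2}e^{-\mu t}f\|_{L^2(\cC)}.$$
On bounded time intervals we use the restriction norms. The trace inequality $|v|_{1/2}\le C\|v\|_1$, and the Moser inequalities for products, commutators and compositions, hold uniformly in $\mu$. This is seen by rescaling cubes of side $1/\mu$.

\section{Local Theory}

\subsection{A model system.}
Let $g$ be a metric on $\bR\times S$ and $\Pi$ any symmetric tensor on $\cC$. Assume that $(g,\Pi)$ is close to $(g_m,\Pi_m)$ in $C^{k_0}$, for a fixed large $k_0$. We consider the following linear system for a bulk field $v=(v_D,v_N)$ and a field $f$ on $\cC$:
\be\label{model}
\begin{aligned}
\Box_gv&=c\,\p^{\le1}v+G_0&&\text{in }\bR\times S,\\
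v_D&=cf+G_1,\qquad \nu v_N=c\,\p^{\le1}f+cv+G_2&&\text{on }\cC,\\
Pf&=c\,\p^{\le1}f+c\,\p^{\le1}v+G_3&&\text{on }\cC.
\end{aligned}
\ee
Each $c$ denotes a smooth matrix, and $\p^{\le1}$ denotes the collection of derivatives of order at most one.

The uncoupled Dirichlet and Neumann problems for $\Box_g$, and the equation $Pf=G$, have unique smooth solutions vanishing in the past, cf.~\cite[\S24.1]{Ho}, \cite{Ik}. With $\la\cdot,\cdot\ra$ the inner product of $|\cdot|_0$, the usual energy inequalities for large $\mu$ are
\begin{align}
\mu\|w\|_1^2+|\nu w|_0^2&\le C\big(\mu^{-1}\|\Box_gw\|_0^2+|w|_1^2\big),\label{DirE}\\
\mu\|w\|_1^2&\le C\big(\mu^{-1}\|\Box_gw\|_0^2+|\la\nu w,\dot w\ra|\big),\label{NeuE}\\
\mu|f|_1^2&\le C|\la Pf,\dot f\ra|.\label{PE}
\end{align}
The difficulty in \eqref{model} is that $|v_N|_1$ is not controlled. It is overcome by the fact that $P$ and $\Box_\cC$ have disjoint characteristic sets. Define
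$$|w|_*=|\Box_\cC w|_{-1}+\mu^{1/2}|w|_{1/2},\qquad |f|_\sharp=|f|_1+|Pf|_{-1/2},$$
and note that $\mu|w|_0\le|w|_*$.

\begin{lemma}\label{bilinear}
For large $\mu$,
\be\label{trace}
|w|_*\le C\big(|\nu w|_0+\mu^{1/2}\|w\|_1+\mu^{-1/2}\|\Box_gw\|_0\big).
\ee
If $D_1,D_2$ are first order differential operators on $\cC$, then
\be\label{bil}
|\la D_1f,D_2w\ra|\le C|f|_\sharp|w|_*.
\ee
\end{lemma}

\begin{proof}
Extend $y\in C_c^\infty(\cC)$ to the solution of $\Box_gy=0$ which vanishes in the past. By \eqref{DirE}, $\mu^{1/2}\|y\|_1+|\nu y|_0\le C|y|_1$. Contract the polarized stress-energy tensor of $w$ and $y$ with $e^{-2\mu t}\nu$, where $\nu$ is cut off near $\cC$. The divergence theorem gives
$$\Big|\int_\cC e^{-2\mu t}\big(\nu w\,\nu y-g_\cC(dw,dy)\big)\Big|\le C\big(\mu\|w\|_1+\|\Box_gw\|_0\big)\|y\|_1.$$
After an integration by parts on $\cC$, \eqref{trace} follows by duality.

For a large constant $C_*$, the operator $C_*\mu^2-(P-c_*\Box_\cC)$ is elliptic and coercive on the weighted spaces. So we can write $f=C_*\mu^2y-Py+c_*\Box_\cC y$ with $|y|_3\le C|f|_1$. Applying $P$ and using elliptic regularity again gives $|Py|_{3/2}\le C|f|_\sharp$. Let $D=D_2^*D_1$, which has order $2$ when $\mu$ is counted as a derivative. The three terms of $\la Df,w\ra$ are bounded by constant multiples of
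$$\mu|y|_3|w|_0,\qquad |Py|_{3/2}|w|_{1/2},\qquad |y|_3\big(|\Box_\cC w|_{-1}+\mu|w|_0\big).$$
For the last, commute $\Box_\cC$ through $D$ and move it to $w$. This proves \eqref{bil}.
\end{proof}

\begin{proposition}\label{linear}
For smooth $G_i$ on $\{t\le t_1\}$ vanishing for $t\le0$, the system \eqref{model} has a unique smooth solution vanishing for $t\le0$. For large $\mu$,
\be\label{base}
\mu^{1/4}\big(\|v\|_1+|f|_1\big)\le C[G],\qquad [G]=\|G_0\|_0+|G_1|_1+|G_2|_{1/2}+|G_3|_0,
\ee
with constants depending only on the $C^{k_0}$ norms of the coefficients. The solution is a tame function of the $G_i$ and the coefficients.
\end{proposition}

\begin{proof}
Extend everything to $t\in\bR$, with $(g,\Pi,c,G)=(g_m,\Pi_m,0,0)$ for large $|t|$. Given $(v,f)$, insert it in the right sides of \eqref{model}, and let $(\tilde v,\tilde f)$ solve the resulting uncoupled problems. Put
$$[v]=\mu^{1/2}\|v\|_1+|\nu v|_0+|v_D|_1+|v_N|_*.$$
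We apply \eqref{DirE} to $\tilde v_D$, and \eqref{NeuE}, \eqref{trace} to $\tilde v_N$. By \eqref{bil}, the boundary term in \eqref{NeuE} is at most $C(|f|_\sharp+\mu^{-1/2}|cv+G_2|_{1/2})|\tilde v_N|_*$. Hence
$$[\tilde v]\le C\big(\mu^{-1}[v]+|f|_\sharp+[G]\big).$$
Next, $\mu^{1/2}|P\tilde f|_{-1/2}\le C([v]+|f|_1+[G])$. In \eqref{PE} we bound the tangential derivatives of $v_N$ by \eqref{bil}, and all other terms in $L^2$. This gives
$$\mu^{1/2}|\tilde f|_\sharp\le C\big([v]+|f|_1+[G]\big).$$
So $(v,f)\mapsto(\tilde v,\tilde f)$ contracts the norm $[v]+\mu^{1/4}|f|_\sharp$ by a factor $C\mu^{-1/4}$.

Let $Z$ range over $\p_t$, $\Omega_i$ and $(1-r)\p_r$, and apply $\mu^{s-1-|I|}Z^I$, $|I|\le s-1$, to the equations. In the norm $[\,\cdot\,]$ of \eqref{base}, the commutators are bounded by the norms $\|\cdot\|_s$ of the bulk fields and $|\cdot|_s$ of the boundary fields. The missing normal derivatives near $\cC$ are given by the wave equation. Hence for $\mu\ge\mu_s$ the map also contracts the corresponding norm of order $s$. The iterates starting from zero are smooth and vanish for $t\le0$, and they converge to a smooth solution satisfying \eqref{base}. Estimating the commutators by Moser's inequality gives the tame bounds.

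Finally, suppose $(v,f)$ solves the homogeneous system for $t\le t_1$. Extend it with compact support. It is then a fixed point of the map, for sources supported in $t\ge t_1$, and so satisfies \eqref{base} on $\bR\times S$. Letting $\mu\to\infty$ shows that it vanishes for $t\le t_1$.
\end{proof}

\subsection{Local existence.}

\begin{theorem}\label{local}
Fix $t_1$. Let $\hat g$ be a metric on $[0,t_1]\times S$, sufficiently close to $g_m$ in $C^\infty$, with $\Ric_{\hat g}$ flat. Then there is a smooth vacuum metric $g$ with $g-\hat g$ flat and $g_\cC=\hat g_\cC$, and $g\to g_m$ in $C^\infty$ as $\hat g\to g_m$. Near $t=0$ it is unique up to diffeomorphisms fixing the slice and the wall. The same holds for any other inner radius less than $2m$.
\end{theorem}

\begin{proof}
Let $V=-\tr_g(\nabla^g-\nabla^{\hat g})$ and $\cR(g)=\Ric_g+\frac12\cL_Vg$. We solve $\cR(g)=0$ among metrics with $g-\hat g$ flat, $g_\cC=\hat g_\cC$ and $V=0$ on $\cC$. The Bianchi identity then gives a homogeneous wave equation for $V$, so $V=0$ and $g$ is vacuum.

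This class of metrics has a tame chart. Take flat $u$ with $u^\tT=0$ and $(\p_ru)(\p_r,\cdot)=0$ on $\cC$, where $\tT$ denotes the part tangent to $\cC$. Put $g=\hat g+u+(r-1)(dr\otimes\Theta+\Theta\otimes dr)$, where $\Theta=|dr|^{-2}V^\flat|_\cC$ is computed from $\hat g+u$. We apply the Nash--Moser theorem \cite{Ham} to $(\hat g,u)\mapsto(\hat g,\cR(g)-\Ric_{\hat g})$ near $(g_m,0)$. Write $L$ for the linearization of $\cR$. It suffices to show that, for $g$ in the class and flat $G$, the problem
\be\label{lin}
L\bar h=G,\qquad \bar h^\tT=0\ \text{ and }\ V'_{\bar h}=0\ \text{ on }\cC
\ee
has a unique flat solution, with tame estimates. Recall that $L=-\frac12\Box_g$ and $V'_h=\beta h$ up to lower order terms, where $\beta=-\mathrm{div}+\frac12d\,\tr$.

We look for $\bar h=h+\cL_\xi g$, where
\be\label{xi}
V'_{\cL_\xi g}=\cL_\xi V,\qquad Lh=G-\cL_\xi\cR(g).
\ee
The first equation is a wave equation for $\xi$, and implies $L(\cL_\xi g)=\cL_\xi\cR(g)$. Hence $L\bar h=G$. Now apply $\beta$ to the second equation. The term $\beta\Ric'_h$ is of first order in $h$, and $\beta\cL_Vh=\nabla_V\beta h$ up to such terms. The second derivatives of $\xi$ enter $\beta\cL_\xi\cR(g)$ only through $\Box_g\xi$. So $\Xi=V'_h$ satisfies an equation
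\be\label{Xi}
\Box_g\Xi=-2\beta G+c\,\p^{\le1}(\Xi,h,\xi).
\ee

Let $k=h-\frac12(\tr\,h)g$. On $\cC$ we impose
\be\label{bc}
\xi=f\nu,\quad k(\nu,\nu)=0,\quad k^\tT=2f\Pi,\quad \Xi=-f\nabla_\nu V,\quad (V'_h)^\tT=\Xi^\tT.
\ee
The second and third conditions give $h^\tT=-2fA$, that is, $\bar h^\tT=0$. As $V=0$ on $\cC$, the fourth says $\Xi+\cL_\xi V=0$. The last has the form $\nu(k(\nu,\cdot)^\tT)=c\,\p^{\le1}f+ch$.

Next linearize the Gauss equation $R_{g_\cC}=H^2-|A|^2+\tr_\cC\Ric-\Ric(\nu,\nu)$ in the direction $h$. With $\delta^*\Xi=\frac12\cL_\Xi g$, equations \eqref{xi} and \eqref{bc} turn it into
\be\label{feq}
2Pf=\delta^*\Xi(\nu,\nu)-\tr_\cC\delta^*\Xi+c\,\p^{\le1}(f,h,\xi)+cG.
\ee

We now regard $\Xi$ as an independent unknown. Then \eqref{xi}--\eqref{feq} is a system of the form \eqref{model}, with $v_N=k(\nu,\cdot)^\tT$, and Proposition \ref{linear} solves it. For this solution, \eqref{Xi} and \eqref{feq} also hold with $V'_h$ in place of $\Xi$. So $V'_h-\Xi$ solves a homogeneous wave equation, with zero tangential part on $\cC$ and a Robin condition on its normal part. It vanishes by Proposition \ref{linear}, and so $\bar h$ solves \eqref{lin}.

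Conversely, given a solution $\bar h$ of \eqref{lin}, solve the first equation in \eqref{xi} with $\xi^\tT=0$ and $k(\nu,\nu)=0$ on $\cC$; the latter is a Robin condition on the normal part of $\xi$. This produces a solution of \eqref{xi}--\eqref{feq}, so $\bar h$ is unique. Existence for the nonlinear problem follows.

For uniqueness, take the solution just found as $\hat g$. A wave map with Dirichlet data puts any other solution in the gauge $V=0$ for a short time. Its coordinate $u$ in the chart solves the linearized equation with a quadratic source. So for some $d$,
$$\|u\|_{C^0}\le C\|u\|_{C^d}^2\le C\|u\|_{C^0}\|u\|_{C^{2d}}\quad\text{on }\{t\le\tau\},$$
uniformly for small $\tau$. Since $u$ is flat, it vanishes for small $\tau$.
\end{proof}

\begin{remark}
Data which solve the constraints and are Schwarzschild near the wall are compatible. Theorem \ref{local} gives many other compatible data: deform the wall metric slightly during a bounded time interval, and take a later slice of the solution.
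\end{remark}

\section{Curvature Equations}

Let $g$ be a cavity solution near $g_m$. Let $\vartheta:(TM,g)\to(TM,g_m)$ be the isometry which is the identity on $\cC$ and commutes with parallel transport along $U$. Under $\vartheta$, the connection of $g$ becomes $\nabla^{g_m}+\Gamma$ with $\Gamma(U)=0$, and its Weyl tensor becomes $W_m+\phi$. Our unknown is
$$X=X(g)=(\phi,z,a),\qquad z=(\vartheta-\mathrm{Id},\Gamma),\qquad a=A-A_m.$$
Extend $\nu$ and $T$ to the $g_m$-orthonormal fields $N^{-1}(\p_r+\sqrt{2m}\,U)$ and $N^{-1}(U+\sqrt{2m}\,\p_r)$. The tensor $\phi$ is equivalent to the pair $\phi_D=\phi(\nu,\cdot,\nu,\cdot)$, $\phi_N=\phi(\cdot,\cdot,\cdot,\nu)|_{\nu^\perp}$. Two scalars play a special role:
$$\rho=\phi(T,\nu,T,\nu),\qquad \alpha=\tr_{S^2}a.$$

\begin{lemma}\label{system}
In the bulk,
\be\label{bulk}
\Box_g\phi=c\,\p^{\le1}(\phi,z),\qquad Uz=c\,(\phi,z).
\ee
On $\cC$, with $\p$ denoting tangential derivatives,
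\be\label{wall}
z=ca,\qquad\phi_D=ca,\qquad \nu\phi_N=c\,\p^{\le1}a+c\phi,\qquad Pa=c\,\p^{\le1}(a,\phi_N),
\ee
\be\label{extra}
\Delta a=\nabla^2\alpha+c\,\p^{\le1}(a,\phi_N),\qquad \rho=N\alpha+c_0a,\qquad P\alpha=2N\nu\rho+c_0\,\p(a,\phi_N)+c\,(a,\phi).
\ee
The matrices $c,c_0$ are smooth functions of the point of $S$ and of $X$; on $\cC$ they involve only the component $a$. In the equations for $\Box_g\phi$, $Pa$ and $P\alpha$ they may also depend on first derivatives. The matrices $c_0$ vanish at $X=0$.
\end{lemma}

\begin{proof}
The first equation in \eqref{bulk} is $\Box W=W*W$. The second consists of Cartan's two structure equations, contracted with $U$. On $\cC$ we have $\vartheta=\mathrm{Id}$, and $\Gamma$ is determined by $a$ in tangential directions and vanishes on $U$. This gives $z=ca$.

The Gauss equation \eqref{GC} gives $\phi_D=ca$. Its $TT$ component, combined with \eqref{constr}, reads $W(T,\nu,T,\nu)=\det(A|_{S^2})-1$, which gives the formula for $\rho$. The identity $\mathrm{div}\,W=0$ expresses $\nu\phi_N$ through tangential derivatives of the tangential part of $W$, and this part is determined algebraically by $\phi_D$. That is the Neumann condition. With $B=\phi_N$ and $\sigma=B(T,\cdot,T)$, the same identity gives
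\be\label{Bi}
\nu\rho+\mathrm{div}_{S^2}\sigma=c\,(a,\phi).
\ee

Since $\nabla A_m=0$, two uses of the Codazzi equation give Simons' identity
\be\label{Simons}
\nabla_a\nabla_bA_{cd}=\nabla_c\nabla_dA_{ab}+\nabla_cB_{adb}+\nabla_aB_{bcd}+(\mathrm{Rm}_\g*a)_{abcd}.
\ee
Its $S^2$-trace in the first two indices is the first equation in \eqref{extra}. By \eqref{constr}, $\Pi^{ab}\nabla_dA_{ab}=0$, so $\Pi^{ab}\nabla_c\nabla_dA_{ab}$ is quadratic in $\nabla a$. Contracting \eqref{Simons} with $\Pi^{ab}$ thus gives the equation for $Pa$.

Finally take the $S^2$-trace of that equation. We have $\Pi_m^{ab}=p\g^{ab}+(p-2N)T^aT^b$ with $p=N+m/N$, and $B$ is trace-free. At $a=0$, the two terms in $\nabla B$ therefore contribute $(p-2N)\,\mathrm{div}\,\sigma$ and $-p\,\mathrm{div}\,\sigma$. With \eqref{Bi}, this gives the equation for $P\alpha$.
\end{proof}

Put
$$\cN_s(X,t)=\|(\phi,z)\|_{H^s([t-1,t]\times S)}+\|a\|_{H^s([t-1,t]\times S^2)}.$$
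This norm controls $g-g_m$ in $H^s$ on $[t-1,t]$. It is controlled by the $C^{s+2}$ norm of $g-g_m$ on $[t-2,t]$.

\begin{proposition}\label{noloss}
There are $s_0$ and $\delta_0>0$ with the following property. Let $g$ be a smooth cavity solution on $[-2,t_1)\times S$, $t_1<\infty$, with $\cN_{s_0}(X,t)\le\delta_0$ for $0\le t<t_1$. Then for every $s\ge s_0$,
\be\label{step}
\cN_s(X,t')\le C_s\,\cN_s(X,t),\qquad 0\le t\le t'\le t+1,\quad t'<t_1.
\ee
Moreover $g$ extends past $t_1$ as a smooth cavity solution.
\end{proposition}

\begin{proof}
Let $\theta$ be a function of time which vanishes before $t-1$ and equals $1$ after $t$. Write $[X]_s=\|(\phi,z)\|_s+|a|_s$ for the weighted norm on $[t-1,t']$. Apply $\mu^{s-1-|I|}\theta Z^I$, $|I|\le s-1$, to \eqref{bulk} and \eqref{wall}, as in Proposition \ref{linear}. The result is a system \eqref{model} for the derivatives of $(\phi,a)$. By Moser's inequalities its sources, which include $\theta\,\p Z^Iz$, satisfy $[G]\le C_s[X]_s$. So \eqref{base} and the wave equation give
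$$\mu^{1/4}\big(\|\theta\phi\|_s+|\theta a|_s\big)\le C_s[X]_s.$$
The fields $\p_t,\Omega_i$ commute with $U$. Integrating the equation for $z$ inward from $\cC$ gives $\mu^{1/2}\|\theta z\|_s\le C_s[X]_s$. Thus $\mu^{1/4}[\theta X]_s\le C_s[X]_s$, and a large choice of $\mu$ proves \eqref{step}.

It follows that $g$ is smooth up to $t_1$. Extend $g-g_m$ beyond $t_1$ by a bounded linear extension operator in $t$. If $s_0$ is large and $\delta_0$ is small, Theorem \ref{local} applies at $t_1$ and continues $g$ as a smooth solution of \eqref{Ein}, \eqref{Dir}. The ordinary Cauchy problem extends it a little across the spacelike inner boundary. The construction of \S2.3 then continues the gauge past $t_1$.
\end{proof}

\section{Decay at High Frequency}

We express the decay of high frequencies as a compactness property of solutions which have been bounded for a long time.

\begin{proposition}\label{compact}
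There is $s_1\ge20$ such that the following holds for $s\ge s_1$. Let $x_j=(\phi_j,z_j,a_j)$ be defined on time intervals increasing to $(-\infty,0)$ or to $\bR$, with $\sup_t\cN_s(x_j,t)\le1$. Assume one of the following.
\begin{enumerate}
\item[(i)] $x_j$ is a constant multiple of $X(g_j)$, where the $g_j$ are smooth cavity solutions and $\sup_t\cN_s(X(g_j),t)\to0$.
\item[(ii)] $x_j$ is of class $C^{s+2}$ and solves a linear system of the form \eqref{bulk}--\eqref{extra}, up to errors tending to zero in $C^s$. The coefficients, including $g_j$ and $\Pi_j$, converge in $C^s$ to their values at $X=0$, and $g_j=g_m$ on $\cC$.
\end{enumerate}
If $x_j$ converges weakly to a smooth limit, then it converges strongly in $H^s$ on compact time intervals.
\end{proposition}

In this section $Z$ ranges over $\p_t$ and $\Omega_i$. We pass to subsequences freely and often omit the index $j$. Limits in $j$ are always taken before limits in the width $\eta$ of a boundary layer. Let $\chi_\eta(x)=\chi_1(x/\eta)$, where $\chi_1$ increases from $0$ to $1$ on $[-2,-1]$.

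\subsection{No concentration at the wall.}

\begin{lemma}\label{noconc}
Let $g_j\to g_m$ in $C^3$, with $g_j=g_m$ on $\cC$. Let $y_j\in H^2$ be supported in a fixed compact subset of $\{2m<r\le1\}$, with $y_j\rightharpoonup0$ in $H^1$. Suppose that $\Box_{g_j}y_j$ and $\nu y_j|_\cC$ are bounded in $L^2$. Then
$$\lim_{\eta\to0}\limsup_j\|y_j\|_{H^1(x\ge-\eta)}=0.$$
In particular $y_j\to0$ in $H^{1/2}(\cC)$.
\end{lemma}

\begin{proof}
Let $q(x)=F/r^2$, so that $q'(0)>0$ by \eqref{key}. Dividing the equation by $g_j^{xx}$ gives
\be\label{ode}
y''-\ddot y+q\Delta y=G+x\sum Z(c_j\p y),
\ee
where $G$ is bounded in $L^2$ and $c_j\to0$ in $C^1$. Let $\omega$ be dual to Schwarzschild time, and let $k^2$ be the eigenvalue of $-\Delta$. Take a smooth function $\psi(\omega^2,k^2)$, homogeneous of degree zero at infinity. It defines a tangential pseudodifferential operator commuting with the left side of \eqref{ode}. Put $w=\psi y$ and $e(w)=|w'|^2+|\dot w|^2-q|\nabla w|^2$, where $\nabla$ is the gradient on $S^2$.

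For any smooth $\chi(x)$, the multipliers $\chi w$ and $2\chi w'$ give
\begin{gather}
\int\chi|w'|^2=\int\chi\big(|\dot w|^2-q|\nabla w|^2\big)+o(1),\label{Lag}\\
\int\chi q'|\nabla w|^2+\chi(0)\int_\cC e(w)=2\int\chi'|w'|^2+2\int\chi w'\,\psi G+o(1).\label{Rel}
\end{gather}
The last term of \eqref{ode} contributes $o(1)$ here. To see this, commute $\psi$ with $c_j$ and integrate by parts; the factor $x$ removes the boundary terms.

We first claim that
\be\label{sign}
\liminf_j\int_\cC e(w)\ge0.
\ee
Only frequencies with $\lambda^2=q(0)k^2-\omega^2\ge0$ matter, and bounded $k$ can be ignored by weak convergence. Put $\zeta=\lambda^2k^{-4/3}$. Given $\epsilon>0$, there are functions $\Phi_\zeta$ on $(-\infty,0]$, bounded and with bounded support uniformly in $\zeta\ge0$, such that
$$\Phi_\zeta(0)=1,\qquad\p_u\Phi_\zeta(0)=\sqrt\zeta,\qquad\|(\p_u^2-\zeta-q'(0)u)\Phi_\zeta\|_{L^2}\le\epsilon.$$
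For large $\zeta$, take $\chi_1(u)e^{\sqrt\zeta u}$. For bounded $\zeta$, multiply the exact Airy solution by $\chi_1(u/L)$. Since $q'(0)>0$, that solution is $O(|u|^{-1/4})$ and its derivative is $O(|u|^{1/4})$, so the error is $O(L^{-1/4})$.

Testing the Fourier transform of \eqref{ode} against $\Phi_\zeta(k^{2/3}x)$ gives, with norms in $L^2(dx)$,
$$|\hat y'(0)-\lambda\hat y(0)|\le\epsilon\|k\hat y\|+C_\epsilon\Big(k^{-1/3}\|\hat G\|+k^{-2/3}\|k\hat y\|+\sum\|\widehat{c_j\p y}\|\Big).$$
After summing over large $k$, the right side is at most $C\epsilon$ in $L^2$ for large $j$. As $y'|_\cC$ is bounded in $L^2$, this proves \eqref{sign}.

Now take $\psi$ supported in $\omega^2\le(q(0)+\eta)k^2$ and equal to $1$ where $\omega^2\le(q(0)+\eta/2)k^2$. By \eqref{Lag}, $\int\chi|w'|^2\le C\eta\int\chi|\nabla w|^2+o(1)$ for $\chi=\chi_\eta$ and for $\chi=\chi_\eta'$. Let $\mathfrak n$ be the finite measure in $x$ which is the weak limit of $|\p y|^2$, integrated over the other variables. Then \eqref{Rel} and \eqref{sign} give
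$$\limsup_j\int\chi_\eta|\p w|^2\le C\,\mathfrak n([-2\eta,-\eta])+C\eta^{1/2},$$
and this tends to zero with $\eta$.

It remains to treat $w=(1-\psi)y$, with $\eta$ fixed. By \eqref{Rel} with $\chi=1$, the integral $\int_\cC e(w)$ is bounded. Apply \eqref{Rel} again, with an increasing bounded $\chi$ of slope $1/\eta_1$ on $[-2\eta_1,0]$. This gives $\limsup_j\int_{x\ge-2\eta_1}|w'|^2\le C\eta_1$. For $\eta_1\ll\eta$, \eqref{Lag} then gives $\limsup_j\int_{x\ge-\eta_1}|\p w|^2\le C_\eta\eta_1$. Let $\eta_1\to0$, and then $\eta\to0$. The last statement follows from the trace inequality for $\chi_\eta y$.
\end{proof}

We record two consequences. Suppose $\psi$ is supported in the open cone $\omega^2>q(0)k^2$ of timelike covectors. Then $\int_\cC e(w)$ controls all first derivatives of $w$ on $\cC$, so by \eqref{Rel}
\be\label{hyp}
\psi y\ \text{ is bounded in }H^1(\cC).
\ee
For any $\psi$ and any test function $\theta$ of time, the multipliers $\theta\chi_\eta\dot w$ and $\theta\chi_\eta w'$ show that fluxes through the wall are limits of interior fluxes:
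\be\label{flux}
\int_\cC\theta\,\dot ww'=\int\theta\chi_\eta'\,\dot ww'+\epsilon_{j,\eta},\qquad \frac12\int_\cC\theta\,e(w)=\int\theta\chi_\eta'|w'|^2+\epsilon_{j,\eta}.
\ee
Here $\lim_{\eta\to0}\limsup_j|\epsilon_{j,\eta}|=0$, by the Lemma and by \eqref{Lag} with the factor $\theta$ inserted.

\subsection{Proof of Proposition \ref{compact}.}
The weak limit solves the system with coefficients at $X=0$. Since it is smooth, we may subtract it and assume $x_j\rightharpoonup0$. This adds errors which tend to zero in $H^{s-1}$ in the second order equations, and in $H^s$ in the others. All statements below are local in time.

For $|I|=s-1$ put $y=Z^I\phi$ and $f=Z^Ia$. In both cases (i) and (ii), Moser's inequalities show that $\Box_gy$ is bounded in $L^2$, and that on $\cC$
\be\label{comm}
\begin{gathered}
\|y_D\|_{H^1}\le C\|a\|_{H^s}+o(1),\qquad \nu y_N-c\,\p f\ \text{ is bounded in }H^{1/2},\\
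Pf-c\,\p y_N\ \text{ is bounded in }L^2.
\end{gathered}
\ee
With \eqref{DirE}, it follows that $\nu y$ is bounded in $L^2(\cC)$. So Lemma \ref{noconc} applies to $y$, multiplied by a cutoff which we suppress. In particular $Pf\to0$ in $H^{-1/2}$.

\medskip

1. \emph{Only rays coming from the wall carry energy.} Let $\fm$ be an $H^s$ microlocal defect measure \cite{Ge} of $\phi_j$ in $\{\frac12<r<1\}$. Its mass on unit time intervals is uniformly bounded. It is supported on the null cone $\{p=0\}$ of $g_m$, where $p$ is the principal symbol of $\Box_{g_m}$. The timelike field $U$ is elliptic there, so $z_j\to0$ in $H^s$ microlocally near the null cone.

For real symbols $u$ of degree $2s-1$, the usual commutator argument gives
$$\Big|\int H_pu\,d\fm\Big|\le C\int|u||\xi|\,d\fm.$$
The constant depends only on the first order coefficients of \eqref{bulk} at $X=0$, and not on $s$. To see that $\Box_{g_j}-\Box_{g_m}$ does not contribute, quantize $u$ as $\sum_{|\beta|=s-1}(\p^\beta)^*u_\beta\p^\beta$, with $u_\beta$ of first order. The commutators with $\p^\beta$ tend to zero by Moser's inequality. Those with $u_\beta$ tend to zero since $g_j\to g_m$ in $C^3$.

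Let $\Phi_\tau$ be the null geodesic flow, parametrized by $t$. Integrating the last inequality gives
\be\label{transport}
\fm(\cO)\le e^{C_1\tau}\sup_{\xi\in\cO}\big(|\xi|/|\Phi_{-\tau}\xi|\big)^{2s}\,\fm(\Phi_{-\tau}\cO)
\ee
for Borel sets $\cO$ whose backward orbits stay in the interior for time $\tau$. Here $C_1$ is independent of $s$.

Consider a null geodesic with angular momentum $k$ and affine parameter $\varsigma$. Put $|\xi|=(\xi_r^2+k^2/r^2)^{1/2}=dt/d\varsigma$. Then
$$\frac{d^2r}{d\varsigma^2}=-\frac{k^2(3m-r)}{r^4},\qquad \frac{d\xi_r}{dt}=(\p_rb)\,\xi_r+\frac{k^2}{r^3|\xi|},\qquad\p_rb<-\tfrac13.$$
A backward ray cannot leave through the inner boundary. Suppose it never reaches the wall. If $k\ne0$, the first equation shows that its affine length is finite, so $|\xi|$ is unbounded. Whether or not $k=0$, the second equation then gives $|\Phi_{-\tau}\xi|\ge c_\xi e^{\tau/4}|\xi|$ with $c_\xi>0$. By \eqref{transport}, these rays have measure zero if $s>2C_1$.

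So $\fm$ is carried by rays which come from the wall. Since $r$ is concave along them, they move inward. In $\{r>2m\}$ this gives
\be\label{ingoing}
\xi_t\xi_x\ge\xi_x^2\quad\fm\text{-almost everywhere}.
\ee

\medskip

2. \emph{The bending waves are damped.} By \eqref{key}, we can choose $\psi$ supported in the cone of timelike covectors and equal to $1$ near the characteristic set of $P_m$. Since $P_mf\to0$ in $H^{-1}$, we have $(1-\psi)f\to0$ in $H^1$.

Put $w=\psi Z^I\rho$ and $\tilde\alpha=\psi Z^I\alpha$. The operators $\psi$ and $Z$ commute with $P_m$ and with $\p_x$, and $N\nu=\p_x$ on $\cC$. By \eqref{hyp}, the term $\psi(c_0\p y_N)$ tends to zero in $L^2$. Hence \eqref{extra} gives, on $\cC$,
\be\label{Wen}
w=N\tilde\alpha+o(1)\ \text{ in }H^1,\qquad P\tilde\alpha=2w'+o(1)\ \text{ in }L^2.
\ee
For $\theta\ge0$, \eqref{flux} and \eqref{ingoing} give
$$\int_\cC\theta\,\dot ww'\ge\frac12\int_\cC\theta\,e(w)-o(1)\ge c\int_\cC\theta|\p w|^2-o(1),$$
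with $c>0$. Let $\mathcal E$ be the measure in $t$ which is the weak limit of
$$\frac12\int_{\Si_t}2N|TZ^I\alpha|^2+\big(N+\tfrac mN\big)|\nabla Z^I\alpha|^2.$$
Multiply the second equation in \eqref{Wen} by $-\theta\p_t\tilde\alpha$ and pass to the limit. We obtain $d\mathcal E/dt+c\,\mathcal E\le0$ as distributions, for some $c>0$. The mass of $\mathcal E$ on unit intervals stays bounded as $t\to-\infty$, so $\mathcal E=0$.

Thus $\alpha\to0$ in $H^s$. The first equation in \eqref{extra} now gives $\Delta f\to0$ in $H^{-1}$. Since also $P_mf\to0$ in $H^{-1}$, we conclude that $a\to0$ in $H^s$.

\medskip

3. \emph{No energy leaves the wall.} We now have $|f|_\sharp\to0$, while $|y_N|_*$ is bounded by \eqref{trace}. Also $y_D\to0$ in $H^1(\cC)$ and $y_N\to0$ in $H^{1/2}(\cC)$. By \eqref{comm} and \eqref{bil}, $\int_\cC\theta\,\dot y\cdot y'\to0$. Take $y=\p_t^{s-1}\phi$ and $\psi=1$ in \eqref{flux}. Then
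$$\lim_{\eta\to0}\int\theta\,u_\eta\,d\fm=0,\qquad u_\eta=\chi_\eta'\,\xi_t^{2s-1}\xi_x/|\xi|^{2s}.$$
On a ray coming from the wall, $u_\eta\ge0$, and $|\xi_t|$ is comparable to $|\xi|$ near the wall. So $u_\eta$ is comparable to $|d\chi_\eta/dt|$, and its time integral across the layer is bounded below.

Let $\cO$ be a compact set of interior points whose rays left the wall at most a time $L$ earlier. Take $\theta=1$ on the relevant time interval. By \eqref{transport}, for small $\eta$,
$$\fm(\cO)\le C\int_\cO\int_0^Lu_\eta\circ\Phi_{-\tau}\,d\tau\,d\fm\le C_L\int\theta\,u_\eta\,d\fm,$$
where the integrand is taken to be zero once the backward ray has reached the wall. Hence $\fm=0$.

\medskip

4. By Step 3 and Lemma \ref{noconc}, $y\to0$ in $H^1$ up to the wall. The wave equation gives the remaining normal derivatives of $\phi$ there. Near the inner boundary the cylinders $\{r=\text{const}\}$ are spacelike. The energy identity for the derivatives of $\phi$ of order $s-1$ therefore bounds $\int|\p^s\phi|^2$ on these cylinders uniformly, and no energy concentrates there. So $\phi\to0$ in $H^s$. Integrating the equation for $z$ from the wall gives $z\to0$ in $H^s$. \qed

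\section{Linearized Equations}

\subsection{The master equations.}
We recall the Regge--Wheeler--Zerilli description of the solutions of $\Ric'_h=0$ at $g_m$. Its covariant form \cite{ST}, \cite{MP} is valid across the horizon; see also \cite{HE} for the formulas below. Decompose $h$ into spherical harmonics.

A mode with $\ell\le1$ is the sum of a linearized Kerr metric and a term $\cL_\xi g_m$. For a mode with $\ell\ge2$, put $\lambda=\frac12(\ell-1)(\ell+2)$ and $\Lambda=\lambda+3m/r$. There are a function $\Psi(t,r)$ and a vector field $\xi$, both given by stationary differential operators applied to the mode, such that
\be\label{RW}
h=h[\Psi]+\cL_\xi g_m,\qquad \Box_2\Psi=\mathcal V\Psi.
\ee
Here $h[\cdot]$ is a linear differential operator, and $\Box_2$ is the wave operator of the $(t,r)$-plane, so that $F\Box_2\Psi=\Psi''-\ddot\Psi$.

For odd parity, $\mathcal V=\ell(\ell+1)/r^2-6m/r^3$. The tensor $h[\Psi]$ has only mixed components, and $h[\Psi](\p_t,\cdot)$ is a nonzero multiple of $(r\Psi)'$ times the odd vector harmonic.

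For even parity, $h[\Psi]=(h_{ab}dx^adx^b+r^2\mathsf Kg_{S^2})Y_\ell$ with $x^a=(t,r)$, and
\be\label{Zer}
\begin{gathered}
\mathcal V=\frac2{r^2\Lambda^2}\Big[\lambda^2\Big(\lambda+1+\frac{3m}r\Big)+\frac{9m^2}{r^2}\Big(\lambda+\frac mr\Big)\Big],\qquad
h_{tt}=r\ddot\Psi+\Big(\frac{\lambda F}\Lambda-\frac mr\Big)\Psi'+\frac{rF\mathcal V}2\Psi,\\
\mathsf K=\Psi'+\mathcal A\Psi,\qquad\mathcal A=\frac1{r\Lambda}\Big[\lambda(\lambda+1)+\frac{3m}r\Big(\lambda+\frac{2m}r\Big)\Big].
\end{gathered}
\ee
In both cases $\mathcal V>0$ for $r\ge2m$.

\begin{lemma}\label{uc}
Let $\Psi$ solve $\Box_2\Psi=\mathcal V\Psi$, be bounded in $C^2$, and vanish on $r=2m$. If $\Psi$ is defined for all $t$, then $\Psi=0$. If it is defined for $t\le0$, then $\Psi=0$ for $r\le2m$.
\end{lemma}

\begin{proof}
On either side of the horizon, $x\to-\infty$ as $r\to2m$, and $\Psi,\dot\Psi,\Psi'$ are $O(F)$. Integrate $(\p_x\mp\p_t)(\Psi'\pm\dot\Psi)=F\mathcal V\Psi$ along characteristics from $x=-\infty$. For $r<2m$ this uses only the past. The function $u(x)=\sup_t|\Psi|$ then satisfies
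$$u(x)\le\int_{-\infty}^x(x-x_1)\,|F\mathcal V|\,u(x_1)\,dx_1.$$
Since $F$ decays exponentially, this Volterra inequality gives $u=0$.
\end{proof}

\subsection{The dipole modes.}
Let $\xi=f\nu+\upsilon T+\xi_\parallel$ on $\cC$, with $\xi_\parallel$ tangent to $S^2$. We determine when $(\cL_\xi g_m)^\tT=0$, using \eqref{Am}.

The $S^2$ component says that $\xi_\parallel$ is conformal Killing. Thus $\xi_\parallel=\nabla Y+\Omega$ and $Nf=Y$, where $Y(t,\cdot)$ is a harmonic with $\ell=1$ and $\Omega(t)$ is a rotation. The mixed component gives $\dot\Omega=0$ and $\upsilon=TY+\upsilon_0(t)$. The $TT$ component gives $T\upsilon=-mf/N$. So, modulo Killing fields of $g_m$,
\be\label{dipole}
\xi=\xi_Y:=N^{-1}Y\nu+(TY)\,T+\nabla Y,\qquad\ddot Y+mY=0.
\ee

The gauge condition $(\cL_\xi g_m)(U,\cdot)=0$ is a triangular system of ordinary differential equations along $U$, first for $g_m(\xi,U)$ and then for $\xi$. It determines $\xi$ from its values on $\cC$. We extend $\xi_Y$ in this way, and call $h_Y=\cL_{\xi_Y}g_m$ a \emph{dipole mode}. It is smooth, periodic in $t$, and odd under the antipodal map.

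The corresponding variation of $A$ is $-\nabla^2f+f(A_m^2-W_m(\nu,\cdot,\nu,\cdot))+\cL_{\xi^\tT}A_m$. Its $S^2$-trace is
\be\label{alphaY}
\alpha=\big(2+2N^2+2m-4N^2\big)f=6mf.
\ee

\begin{proposition}\label{Liouville}
Let $h$ be bounded in $C^{10}$ on $(-\infty,0]\times S$. Suppose that $\Ric'_h=0$, that $h(U,\cdot)=0$, that $h^\tT=0$ on $\cC$, and that the linearized charges vanish. Then $h$ is a dipole mode.
\end{proposition}

\begin{proof}
Consider a mode with $\ell\ge2$, written as in \eqref{RW}. The trace-free $S^2$ component of $h^\tT=0$ shows that the angular part of $\xi$ vanishes on $\cC$. For odd parity, the mixed component then gives $\Psi'+N^2\Psi=0$.

For even parity, the mixed component shows that $\xi$ is normal to $\cC$. The other two components are $\mathsf K+2\xi^r=0$ and $h_{tt}-2m\xi^r=0$, so $h_{tt}+m\mathsf K=0$. By \eqref{Zer}, this is
$$\ddot\Psi+\frac{\lambda F}\Lambda\Psi'+\Big(\frac{F\mathcal V}2+m\mathcal A\Big)\Psi=0\quad\text{at }r=1.$$
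In both cases $\Psi'=-\kappa_1\ddot\Psi-\kappa_2\Psi$ at $r=1$, with $\kappa_1\ge0$ and $\kappa_2>0$. Therefore
$$\mathcal E(t)=\frac12\int_{2m}^1\big(\dot\Psi^2+F(\p_r\Psi)^2+\mathcal V\Psi^2\big)dr+\frac12\big(\kappa_1\dot\Psi^2+\kappa_2\Psi^2\big)\Big|_{r=1}$$
is bounded and satisfies $d\mathcal E/dt=-\dot\Psi^2|_{r=2m}$.

Take a limit $\Psi_\infty$ of time translates of $\Psi$ as $t\to-\infty$. It has constant energy $\mathcal E(-\infty)$, so $\dot\Psi_\infty$ vanishes on the horizon. By Lemma \ref{uc}, $\dot\Psi_\infty=0$. Multiplying the static equation by $\Psi_\infty$ and integrating over $[2m,1]$ gives $\mathcal E(-\infty)=0$. Hence $\Psi=0$ for $r\ge2m$, and then everywhere by Lemma \ref{uc}.

For $\ell\le1$, the linearized Kerr part of $h$ is detected by the charges. Indeed $E=1-\sqrt{1-2m}$ on the Schwarzschild family, and the $J_i$ are Komar integrals. So this part vanishes. Thus every mode of $h$ has the form $\cL_\xi g_m$, and the discussion leading to \eqref{dipole} applies.
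\end{proof}

\section{The Horizon}

For $g_m$, the outgoing null expansion of the coordinate spheres in $S_t$ is $2(1-b)/r$. Its linearization at $r=2m$ under outward displacements is $(2m)^{-2}(1-\Delta)$. By the implicit function theorem, for every metric near $g_m$ there is a unique nearby surface $\cH_t\subset S_t$ with zero expansion. Its area and its outgoing shear $\hat\chi$ are $C^3$ functions of $g\in C^{10}$, and involve only the geometry of $S_t$. The next lemma is a standard form of the area theorem, cf.~\cite{AMS}.

\begin{lemma}\label{area}
For cavity solutions near $g_m$, $\ \frac d{dt}|\cH_t|\ge c\int_{\cH_t}|\hat\chi|^2$ with $c>0$.
\end{lemma}

\begin{proof}
Let $\mathbf n$ be the outward unit normal to $\cH_t$ in $S_t$. The normal velocity of $\cH_t$ is $(U+\mathbf n)+u\,\mathbf n$ for some function $u$. Since the expansion stays zero, the Raychaudhuri equation gives $\mathsf Lu=|\hat\chi|^2$, where the stability operator $\mathsf L$ is close to $(2m)^{-2}(1-\Delta)$. So $u\ge0$ by the maximum principle, and integration gives $\int|\hat\chi|^2\le C\int u$. Finally, $\frac d{dt}|\cH_t|$ is the integral of $u$ times the mean curvature of $\cH_t\subset S_t$, which is close to $1/m$.
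\end{proof}

\subsection{The area controls the dipole modes.}
Put
\be\label{def}
\cD(t)=E-\tfrac12E^2-\sqrt{|\cH_t|/16\pi}.
\ee
By Lemma \ref{area}, $\cD$ is nonincreasing. In this section $\la\cdot\ra$ denotes the average over $S^2$.

\begin{lemma}\label{deficit}
There is a quadratic form $Q$, continuous on $C^{10}([-1,0]\times S)$, such that cavity solutions $g=g_m+u$ near $g_m$ satisfy $\cD(0)=Q(u)+O(\|u\|_{C^{10}}^3)$. On dipole modes,
\be\label{QY}
Q(h_Y)=\frac{3m}{2N^2}\,\big\la\dot Y^2+mY^2\big\ra.
\ee
\end{lemma}

\begin{proof}
The mean curvature vector of $\Si_0$ has length $\tr_{S^2}A=2N+\alpha$. So its Hawking mass is
$$m_H(\Si_0)=\tfrac12-\tfrac18\big\la(2N+\alpha)^2\big\ra=E-\tfrac12E^2-\tfrac18\big\la(\alpha-\la\alpha\ra)^2\big\ra.$$
Thus $\cD(0)=\frac18\la(\alpha-\la\alpha\ra)^2\ra+\cD_1(g)$, where $\cD_1(g)=m_H(\Si_0)-m_H(\cH_0)$.

The function $\cD_1$ is defined for all metrics near $g_m$ and is rotation invariant. So its derivative at $g_m$ sees only the spherically symmetric part of a variation. In spherical symmetry, the differential of the Hawking mass of the orbits is linear in the Ricci tensor. Hence this derivative is $h\mapsto\mathsf l(\Ric'_h)$, for a continuous linear functional $\mathsf l$. Let $Q_1$ be the quadratic Taylor term of $\cD_1(g)-\mathsf l(\Ric_g)$. Then $\cD_1=Q_1(u)+O(\|u\|^3)$ for \emph{all} vacuum metrics $g_m+u$. This proves the first statement.

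We compute $Q_1(h_Y)$ on the vacuum metrics $\varphi_\epsilon^*g_m$, where $\varphi_\epsilon$ is the flow of a smooth extension of $\xi_Y$. For these, $\cH_0$ is a section of the Schwarzschild horizon and has Hawking mass $m$. The surface $\varphi_\epsilon(\Si_0)$ is the graph of a map $y$ from $S^2$ to the $(t,r)$-plane, with displacement $\epsilon(f\nu+\upsilon T)+O(\epsilon^2)$. Here $f=Y/N$ and $\upsilon=\dot Y/N$. As $\ell=1$, the trace-free second fundamental form of the graph is $O(\epsilon^2)$.

Let $\bar r$ be its area radius and $\mathrm{Sec}$ the ambient sectional curvature of its tangent planes. The Gauss and Gauss--Bonnet formulas give $m_H=\frac{\bar r}{8\pi}\int\mathrm{Sec}\,dA+O(\epsilon^4)$. Let $|dy|^2$ be taken with the Lorentz metric of the plane. Up to $O(\epsilon^3)$,
$$dA=\big(r^2+\tfrac12|dy|^2\big)dA_{S^2},\qquad\mathrm{Sec}=\frac m{r^3}\big(2-3|dy|^2\big),\qquad\la|dy|^2\ra=2\epsilon^2\la f^2-\upsilon^2\ra.$$
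Since $r=1+\epsilon Nf+O(\epsilon^2)$, we obtain, to the same order,
$$\frac{m_H}m=\big\la r^2+\tfrac12|dy|^2\big\ra^{1/2}\big\la r^{-1}-|dy|^2\big\ra=1+\tfrac32\epsilon^2\big\la(N^2-1)f^2+\upsilon^2\big\ra.$$
So $Q_1(h_Y)=\frac32m\la\upsilon^2\ra-3m^2\la f^2\ra$. By \eqref{alphaY}, the other term of $\cD(0)$ contributes $\frac92m^2\la f^2\ra$. The sum is \eqref{QY}.
\end{proof}

\subsection{The dipole modes radiate at second order.}
Put $\omega=\sqrt m$. A solution of \eqref{dipole} has the form $Y=Y_++\overline{Y_+}$, where $Y_+$ is $e^{-i\omega t}$ times the linear function on $S^2\subset\bR^3$ with coefficients $\zeta\in\mathbb C^3$. Write $\xi_\zeta=\xi_{Y_+}$.

\begin{lemma}\label{golden}
Let $\zeta\ne0$. There is no complex tensor $h$, bounded in $C^{10}$ on $\bR\times S$, such that $\Ric'_h=0$, $\hat\chi'_h=0$ for all $t$, and $h^\tT=(\cL_{\xi_\zeta}^2g_m)^\tT$ on $\cC$.
\end{lemma}

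\begin{proof}
Suppose that $h$ exists. Passing to a limit of the averages $L^{-1}\int_0^Le^{2i\omega\tau}h(t+\tau)\,d\tau$, we may assume that it is proportional to $e^{-2i\omega t}$. Consider an even mode of $h$ with $\ell=2$.

All sections of the Schwarzschild horizon have zero expansion and shear. So we may compute in the gauge $h[\Psi]$, and ignore displacements along the horizon. In this gauge the coordinate spheres are umbilic. The linearized shear is therefore a nonzero multiple of the trace-free Hessian of the radial displacement of $\cH_t$, and this displacement must vanish. The linearized expansion of the sphere $r=2m$ is then zero. By \eqref{Zer}, this says
$$0=r\dot{\mathsf K}-h_{tt}=\big(\lambda+\tfrac32\big)\dot\Psi\quad\text{at }r=2m.$$
So $\Psi=0$ by Lemma \ref{uc}. Hence the $\ell=2$ part of $(\cL_{\xi_\zeta}^2g_m)^\tT$, which has even parity, equals $(\cL_{\xi'}g_m)^\tT$ for a vector field $\xi'$ proportional to $e^{-2i\omega t}$.

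This $\ell=2$ part depends linearly and equivariantly on the trace-free part of $\zeta\otimes\zeta$, which is nonzero. The trace-free symmetric tensors form an irreducible representation. So the same conclusion holds for $\zeta=(1,i,0)$, for which $\cL_{\xi_\zeta}^2g_m$ has only an $\ell=2$ part.

Use polar coordinates $(\theta,\varphi)$, and let $\mathcal K=\p_t+\omega\p_\varphi$. This Killing field commutes with $\xi_\zeta$. After projecting $\xi'$ onto its $e^{2i\varphi}$ component, it commutes with $\xi'$ as well. Evaluating on $(\mathcal K,\mathcal K)$ gives $\xi_\zeta^2u=\xi'u$ on $\cC$, where
$$u=g_m(\mathcal K,\mathcal K)=-1+2m/r+mr^2\sin^2\theta.$$
On the equator of the wall, $du=0$, $\p_r^2u=6m$, $\xi_\zeta r=Y_+$ and $\xi_\zeta\theta=0$. So the identity reads $6mY_+^2=0$ there, which is false.
\end{proof}

\section{Completion of Proofs}

Fix $k\ge\max(s_0,s_1,n)+20$. We use Propositions \ref{compact} and \ref{Liouville} together several times, in the following way. A normalized sequence $x_j$ comes from a normalized sequence of metric perturbations. Along a subsequence, these converge locally in $C^{10}$ to a bounded solution $h$ of the linearized problem, and $x_j$ converges weakly to the linearization of $X$ in the direction $h$. If the charges of $h$ vanish, then $h$ is a dipole mode. The weak limit is then smooth, and so the convergence is strong.

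\subsection{Proof of Theorem \ref{ThmI}.}

\begin{proposition}\label{orbital}
There are $\epsilon,C>0$ such that every smooth cavity solution on $[-2,0]\times S$ with $\cN_k(X,0)\le\epsilon$ extends to all $t\ge0$, with $\cN_k(X,t)\le C\cN_k(X,0)$.
\end{proposition}

\begin{proof}
Suppose not. By Proposition \ref{noloss}, there are solutions $g_j$ with $0<\epsilon_j=\cN_k(X_j,0)\le j^{-2}$, and first times $t_j$ at which $\cN_k(X_j,t_j)=j\epsilon_j$. By \eqref{step}, $t_j\to\infty$.

Translate $t_j$ to $0$ and put $x_j=X_j/(j\epsilon_j)$. The charges of $g_j$ are conserved, so they differ from those of $g_m$ by $O(\epsilon_j)$. Hence $(g_j-g_m)/(j\epsilon_j)$ converges to a dipole mode $h_Y$, and $x_j$ converges strongly for $t<0$. By \eqref{step}, $1\le C_k\cN_k(x_j,-1)$, so $Y\ne0$.

Return to the original time. By Lemma \ref{deficit}, $\cD(t_j)/(j\epsilon_j)^2\to Q(h_Y)>0$. But $\cD(t_j)\le\cD(0)\le C\epsilon_j^2$. This is a contradiction.
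\end{proof}

Given the initial data, Lemma \ref{corner} and Theorem \ref{local} provide a solution on $[0,6]\times\hat S$, as close to $g_m$ in $C^\infty$ as we wish. The map of \S2.3 is defined on $[1,5]\times S$. It is close to the inclusion and is the identity on $\cC$. Interpolate it with the inclusion during $1\le t\le2$. The pulled back metric induces the given data on $S_0$ and is a cavity solution on $[2,5]\times S$. Proposition \ref{orbital} continues it for all time, with the stated bound. Uniqueness follows from Lemma \ref{corner} and Theorem \ref{local}, applied at the slice in question. \qed

\subsection{Proof of Theorem \ref{ThmII}.}
Call a cavity solution on $\bR\times S$ \emph{$\delta$-small} if $\sup_t\cN_k(X,t)\le\delta$. It need not be smooth.

\begin{proposition}\label{rigid}
For small $\delta$, a $\delta$-small solution for which $|\cH_t|$ is constant is independent of $t$. Two $\delta$-small solutions which are independent of $t$ and have the same charges are equal.
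\end{proposition}

\begin{proof}
Suppose the second statement fails along a sequence $\delta_j\to0$. Normalize the differences of the two solutions in $\cN_{k-10}$. They satisfy (ii) of Proposition \ref{compact} and have zero charges. So they converge strongly to a nonzero dipole mode which is independent of $t$. There is no such mode.

Suppose the first statement fails for a sequence $g_j$ with $\delta_j\to0$. By Lemma \ref{area}, $\hat\chi=0$ for each $g_j$. Put $\sigma_j=\sup_t\cN_{k-10}(\p_tX_j,t)>0$, and translate so that the norm at $t=0$ is at least $\sigma_j/2$. The sequence $\p_tX_j/\sigma_j$ satisfies (ii) and has zero charges. Hence
\be\label{first}
\p_tg_j/\sigma_j\to\p_th_Y\quad\text{for some }Y\ne0.
\ee

Choose a Schwartz function $\kappa(t)$ such that $\kappa*e^{-2i\omega t}=e^{-2i\omega t}$, and whose Fourier transform vanishes outside a small neighborhood of this frequency. In particular $\int\kappa=0$ and $\kappa*h_Y=0$. Write $d_\tau X=X(\cdot-\tau)-X$, so that $d_\tau X_j=O(\sigma_j|\tau|)$ in $\cN_{k-10}$.

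Let $\cF(X)=0$ be any of the nonlinear equations satisfied by $X_j$. It is also satisfied by the time translates of $X_j$. Expand $\cF(X_j+d_\tau X_j)=0$ and integrate against $\kappa(\tau)$:
\be\label{Taylor}
\cF'(X_j)(\kappa*X_j)=-\frac12\int\kappa(\tau)\,\cF''(X_j)(d_\tau X_j,d_\tau X_j)\,d\tau+O(\sigma_j^3).
\ee
So $\kappa*X_j$ solves the linearization of \eqref{bulk}--\eqref{extra} at $X_j$, with errors $O(\sigma_j^2)$ in $C^{k-20}$. It has zero charges.

We claim that $\sup_t\cN_{k-20}(\kappa*X_j,t)=O(\sigma_j^2)$. Otherwise, after normalization and translation, its real and imaginary parts satisfy (ii). It would then converge strongly to a nonzero complex dipole mode. This is impossible, because its frequencies stay away from $\pm\omega$.

Hence $\kappa*g_j/\sigma_j^2$ converges along a subsequence to a bounded tensor $h_2$, with $h_2^\tT=0$ on $\cC$. The expansion \eqref{Taylor} applies equally to $\cF(g)=(\Ric_g,\hat\chi)$. Divide it by $\sigma_j^2$ and use \eqref{first}. With derivatives taken at $g_m$, we get
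$$\cF'h_2=-\tfrac12\,\kappa*\cF''(h_Y,h_Y).$$
On the other hand, $\cF(\varphi_\epsilon^*g_m)=0$ for the flow $\varphi_\epsilon$ of $\xi_Y$. Differentiating twice gives $\cF'(\cL_{\xi_Y}^2g_m)=-\cF''(h_Y,h_Y)$. Since $\kappa*\cL_{\xi_Y}^2g_m=\cL_{\xi_\zeta}^2g_m$, the tensor $h=\cL_{\xi_\zeta}^2g_m-2h_2$ satisfies $\cF'h=0$. This contradicts Lemma \ref{golden}.
\end{proof}

Let $g$ be the solution of Theorem \ref{ThmI}. Every sequence of its time translates by $t_j\to\infty$ has a subsequence which converges locally in $C^n$ to a $\delta$-small solution with the same charges. The area $|\cH_t|$ of $g$ is monotone and bounded, so the area is constant for the limit. By Proposition \ref{rigid}, the limit is stationary and is determined by $(E,J)$. This proves the convergence to $g_{E,J}$.

The rotations which fix $J$ preserve $g_{E,J}$, again by Proposition \ref{rigid}. If $J=0$, take the Schwarzschild metric of mass $E-E^2/2$, rescale its time so that \eqref{Dir} holds, and put it in the free-fall gauge. This is a $\delta$-small stationary solution with charges $(E,0)$, and so it equals $g_{E,0}$.

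Finally, suppose the data are invariant under the antipodal map. Every step in the construction of $g$ can be made equivariant, so $g$ is invariant as well. We claim that, for small $\delta$ and large $L$,
$$\cN_{k-10}(\p_tX,t)\le\tfrac12\sup_{|t'-t|\le L}\cN_{k-10}(\p_tX,t')$$
for all invariant cavity solutions with $\cN_k\le\delta$ on $[t-L,t+L]$. Otherwise a normalized sequence would converge strongly to a nonzero invariant dipole mode, whereas dipole modes are odd. Since $\p_tX$ is bounded, iterating this inequality shows that it decays exponentially. Integration in $t$ completes the proof. \qed

\end{document}
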